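\documentclass[reqno]{amsart}
\usepackage{amssymb, amsmath, amsthm, hyperref}
\usepackage[margin = 1.3 in]{geometry}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\fF}{\mathcal{F}}
\newcommand{\fD}{\mathcal{D}}
\newcommand{\fY}{\mathcal{Y}}
\newcommand{\fW}{\mathcal{W}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bl}{\mathbf{l}}
\newcommand{\bx}[1]{\langle #1\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Local smoothing for hyperbolic and degenerate cones]{Local smoothing estimates for Fourier integral operators with hyperbolic and degenerate cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
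We prove the local smoothing conjecture of Beltran, Hickman, and Sogge for Fourier integral operators with cinematic curvature. More generally, we determine the sharp gain, up to the endpoint, for cones with any prescribed numbers of positive and negative principal curvatures, at least three in total.
\end{abstract}
\maketitle

\section{Introduction}
In this article, we prove sharp local smoothing estimates for Fourier integral operators whose cones may have principal curvatures of both signs, as well as vanishing ones. Writing $z = (x,t) \in \R^n \times \R$, we consider
\begin{align*}
\fF f(z) := \int_{\R^n} e^{i\phi(z;\xi)}m(z;\xi)\hat f(\xi)\,d\xi.
\end{align*}
Here $m$ is a symbol of order zero that is compactly supported in $z$ and vanishes near $\xi = 0$. The phase $\phi$ is real, smooth, and homogeneous of degree one in $\xi$ on a conic neighborhood of the closed conic support of $m$, and $\partial^2_{z\xi}\phi$ has rank $n$ there. Thus, $\xi \mapsto \nabla_z\phi(z;\xi)$ parametrizes a cone in $\R^{n+1}$. Given integers $n_+ \geq n_- \geq 0$, we say that $\fF$ has \emph{type $(n_+,n_-)$} if, at each point and for some choice of normal, these cones have at least $n_+$ positive and at least $n_-$ negative principal curvatures. We set
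\begin{align*}
r := n_+ + n_-, \qquad k := \lceil r/2\rceil, \qquad \kappa := \frac{n_+ + k}{2}.
\end{align*}
The case $r = n-1$ is the \emph{cinematic curvature condition} of Mockenhaupt, Seeger, and Sogge \cite{MSS}.

Our argument has features in common with Bruce's treatment \cite{Bruce} of the hyperbolic hyperboloid, a surface that contains lines and is not invariant under parabolic rescaling. Bruce estimates all of the rescaled surfaces at once, and he counts concentration along a ruling as ``narrow," to be removed by a Lorentz rescaling. What remains is transverse enough for an orthogonality argument. We face the same two difficulties. As in \cite{Bruce}, we work with all Lorentz rescalings of $\phi$ at once. Their quadratic models may have rulings of dimension as large as $n-1-k$, and we regard sets of directions of at most that dimension as narrow. In the remaining broad case, we use two $L^2$ incidence estimates.

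\begin{theorem}\label{main}
Suppose that $\fF$ has type $(n_+,n_-)$ with $r \geq 3$. If $2 \leq p < \infty$ and
\begin{align}\label{range}
s > (n-1)\Big(\frac12-\frac1p\Big) - \min\Big\{\frac1p,\ \kappa\Big(\frac12-\frac1p\Big)\Big\},
\end{align}
then $\fF : L^p_s(\R^n) \rightarrow L^p(\R^{n+1})$. For every $n \geq r+1$, there is an operator of type $(n_+,n_-)$ that is unbounded whenever $s$ is less than the right-hand side of \eqref{range}.
\end{theorem}

The minimum in \eqref{range} equals $1/p$ exactly when $p \geq 2+2/\kappa$. Since $n_+ \geq k$, we always have $\kappa \geq k$. Taking $r = n-1$, we obtain the following.

\begin{corollary}\label{cor}
Let $n \geq 4$ be even, and suppose that $\fF$ satisfies the cinematic curvature condition. If $2(n+2)/n \leq p < \infty$ and $s > (n-1)(\frac12-\frac1p)-\frac1p$, then $\fF : L^p_s(\R^n) \rightarrow L^p(\R^{n+1})$.
\end{corollary}

\begin{remark}
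The local smoothing conjecture for Fourier integral operators \cite[Conjecture 2.8]{BHS2} asserts this conclusion for $p \geq 2(n+2)/n$ if $n$ is even and for $p \geq 2(n+1)/(n-1)$ if $n$ is odd. (Operators on manifolds are locally finite sums of operators of the above form; see \cite[Section 1.2]{BHS}.) Beltran, Hickman, and Sogge \cite{BHS} proved it for odd $n$. Gao, Liu, Miao, and Xi \cite{GLMX} proved it for $n = 2$, building on work of Guth, Wang, and Zhang \cite{GWZ}. These were the only known cases (see, e.g., \cite{Cardona}), and Corollary \ref{cor} supplies the rest.
\end{remark}

Let us place Theorem \ref{main} among other recent results. For general operators with cinematic curvature and $n_- \geq 1$, the best previous range known to us for the gain $1/p$ is the range $p \geq 2(n+1)/(n-1)$ of \cite{BHS}. Theorem \ref{main} enlarges it whenever $n_+ \neq n_-$, in odd dimensions as well as even ones. For cones with only $r \geq 3$ nonvanishing curvatures, Lee and Seeger \cite{LS} obtained the gain $1/p$, including the endpoint regularity, for $p > 2r/(r-2)$. When $r = n-1$, our exponent $2+2/\kappa$ is the one found by Hickman and Iliopoulou \cite{HI} for H\"ormander operators of the corresponding signature, following \cite{BG} and \cite{GHI}. Most other work concerns definite cones. Gan, He, Li, and Wu \cite{GHLW} reached the exponent of Minicozzi and Sogge \cite{MS} for odd $n$, and X.~Wang \cite{Wang1} improved their range for even $n$. Definite cones are not our subject, but the proof does not exclude them, and for them $2+2/\kappa$ is the Minicozzi--Sogge exponent. Finally, OpenAI has announced a proof of the Euclidean local smoothing conjecture (see \cite{Wang2}), which we do not use.

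We borrow several ideas. Our boxes are versions of the wave envelopes of \cite{GWZ}, and our density is modeled on the wave packet density of \cite{GHLW}. The use of thin radial slices also comes from \cite{GWZ}. Section 3 is a variant of the proof of refined decoupling \cite{GIOW}, and its combination with an $L^2$ bound and a two-ends condition follows Wang and Wu \cite{WW} and \cite{GHLW}. Section 4 uses the high-low method \cite{GSW}, Bourgain's bush argument \cite{Bourgain1}, and the classical projection arguments of Kaufman and Falconer (see \cite{Mattila}). Entropy is used for multiscale bookkeeping, in the spirit of \cite{HS}.

Here is the plan of the article. In Section 2, we define the boxes and state Theorem \ref{density}, which locates a box of high density. In Section 3, we reduce the estimate in Theorem \ref{main} to Theorem \ref{density}. In Section 4, we prove Theorem \ref{density}. Section 5 contains the examples.

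\medskip
{\bf Notation and terminology.} We set $N := n-1$. The parameter $R$ tends to infinity along a sequence, and we pass to subsequences freely. We write $A \lesssim B$ if $A \leq CB$ with $C$ independent of $R$, and $A \lessapprox B$ if $A \leq R^{o(1)}B$; the two-sided versions are $\sim$ and $\approx$. Constants in terms $O(\varepsilon)$ depend only on $n$. A quantity is negligible if it is $O(R^{-C})$ for every $C$. Given a vector $y$, we denote by $[y]_b$ the dyadic cube containing $y$ whose side length lies in $(R^b/2,R^b]$.

\section{Boxes and the geometry of the rays}
In this section, we describe the sets on which the mass of a wave will be measured. Informally, a wave that is large at many times must be dense in some long box, whereas a wave with bounded data cannot be too dense in any box. Theorem \ref{density} is the precise form of the first statement.

After a partition of unity and affine changes of variables, we may assume that $z$ lies in a small ball about the origin, that $\xi = \rho(\omega,1)$ with $\rho > 0$ and $\omega$ in a small ball in $\R^N$, and that $\det\partial^2_{x\xi}\phi \neq 0$. Set
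\begin{align*}
\psi_z(\omega) := R\phi(z/R;(\omega,1)), \qquad |z| \leq c_0R.
\end{align*}
For each $\omega$, the map $z \mapsto (\psi_z(\omega),\nabla\psi_z(\omega),t)$ is a bi-Lipschitz change of coordinates. (The symbol $\nabla$ now refers to $\omega$.) The curves on which the first two components are constant are the rays of direction $\omega$. Let $B(z,\omega)$ be the derivative of $\nabla^2\psi_z(\omega)$ with respect to $t$ along such a ray. The ray is normal to the cone, so $B$ is a nonzero multiple of the second fundamental form with the radial direction removed. Shrinking the balls and reversing $t$ if necessary, we may assume that $B$ always has $n_+$ positive and $n_-$ negative eigenvalues of size $\sim 1$.

Let $\omega^\sigma$ denote the center of $[\omega]_{-\sigma}$. The \emph{box} of a pair $(z,\omega)$ is
\begin{align*}
V(a,b,\sigma,c) := \big([\psi_z(\omega^\sigma)]_a,\ [\nabla\psi_z(\omega^\sigma)]_b,\ [\omega]_{-\sigma},\ [t]_c\big).
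\end{align*}
It has thickness $R^a$, width $R^b$, aperture $R^{-\sigma}$, and length $R^c$. We only use nonnegative parameters that are \emph{admissible}, meaning that
\begin{align*}
b-\sigma \leq a \leq b+\sigma \quad\text{and}\quad c \leq b+\sigma.
\end{align*}
The boxes with $a = b-\sigma$ and $c = b+\sigma$ are Lorentz rescalings of balls. Among them are the supports of wave packets,
\begin{align*}
P_b := V(0,b,b,2b).
\end{align*}

We will count boxes by means of entropy. A \emph{variable} $Y$ is a sequence of random variables, indexed by $R$, that take at most $R^{O(1)}$ values. Its \emph{information} is $-\log_R\bbP(Y=y)$, evaluated at $y = Y$. We call $Y$ \emph{regular} if its information converges in probability to a constant, denoted by $H(Y)$. This constant is then the limit of the Shannon entropy of $Y$ in base $R$. We set
\begin{align*}
H(Y|Z) := H(Y,Z)-H(Z), \qquad I(Y;Y'|Z) := H(Y|Z)-H(Y|Y',Z),
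\end{align*}
and we use the Shannon inequalities without comment. We say that $Y$ \emph{determines} $Y'$ if each value of $Y$ is compatible with at most $R^{o(1)}$ values of $Y'$. If each determines the other, we write $Y \simeq Y'$; such variables are interchangeable in entropies.

\begin{lemma}\label{regular}
Conditioning on events of probability $R^{-o(1)}$ changes the information of a variable by $o(1)$, with conditional probability $1-o(1)$. Given countably many variables, we can choose a subsequence and such events so that every finite tuple of the variables becomes regular, and so that tuples that were already regular keep their entropies.
\end{lemma}
\begin{proof}
We have $\bbP(y|E) \leq \bbP(y)/\bbP(E)$, and the values $y$ with $\bbP(y|E) \leq R^{-\gamma}\bbP(y)$ have total conditional probability at most $R^{-\gamma}$. This proves the first claim. Next, enumerate the tuples and consider the first $j$ of them. Outside an event of probability $o(1)$, their informations are bounded, and those that converge are within $1/j$ of their limits. By pigeonholing, all of these informations are constant up to $1/j$ on a subevent of probability $\gtrsim_j 1$. Let $j \rightarrow \infty$ slowly with $R$, and take a diagonal subsequence.
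\end{proof}

If each value of either of two variables is compatible with at most $R^\gamma$ values of the other, then their informations differ by at most $\gamma+o(1)$ with probability $1-o(1)$. So, by Lemma \ref{close} below, regularizing the boxes with rational parameters regularizes all boxes, and their entropies are Lipschitz functions of the parameters. The same applies to dyadic cubes.

\begin{theorem}\label{density}
Let $r \geq 3$, $0 < \varepsilon \ll 1$, and $2\varepsilon \leq \lambda \leq 1-2\varepsilon$. Let $(z,\omega)$ be a random pair whose boxes are regular. Suppose that $A : [2\varepsilon,\lambda] \rightarrow \R$ is nondecreasing, that $q : [\varepsilon,\lambda/2] \rightarrow \R$ is continuous, and that
\begin{itemize}
\item[\textnormal{(i)}] $H([t]_c \,|\, P_b,[t]_{c'}) \geq A(c')-A(c)$ for $2\varepsilon \leq c \leq c' \leq 2b \leq \lambda$;
\item[\textnormal{(ii)}] $H(P_{b'} \,|\, P_b,[t]_c) \geq q(b)-q(b')$ for $2\varepsilon \leq c \leq 2b \leq 2b' \leq \lambda$;
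\item[\textnormal{(iii)}] $A(\lambda)-A(c) \geq \varepsilon(\lambda-c)$ for $2\varepsilon \leq c \leq \lambda$.
\end{itemize}
Then there exist $\varepsilon \leq \sigma \leq b$ with $b+\sigma = \lambda$ such that, for $a := \max\{b-\sigma,\varepsilon\}$,
\begin{align*}
H(P_{\lambda/2} \,|\, V(a,b,\sigma,\lambda)) + q(\lambda/2) - a + N\sigma \geq q(\varepsilon) + \frac k2\big(A(\lambda)-A(2\varepsilon)\big) - O(\varepsilon).
\end{align*}
\end{theorem}

In the application, $A$ counts the times at which a wave packet contributes, (ii) comes from decoupling, and (iii) is a two-ends condition. We close this section with the two geometric facts that we need.

\begin{lemma}\label{close}
Let $(a,b,\sigma,c)$ be admissible and $\Lambda \geq 1$. Say that $(z',\omega')$ is $\Lambda$-close to $(z,\omega)$ if
\begin{align*}
|(\psi_z-\psi_{z'})(\omega)| \leq \Lambda R^a, \quad |\nabla(\psi_z-\psi_{z'})(\omega)| \leq \Lambda R^b, \quad |\omega-\omega'| \leq \Lambda R^{-\sigma}, \quad |t-t'| \leq \Lambda R^c.
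\end{align*}
Then the first two bounds hold throughout the ball $B(\omega,\Lambda R^{-\sigma})$ with $O(\Lambda^3)$ in place of $\Lambda$. Pairs with the same box are $O(1)$-close, and the pairs $\Lambda$-close to a given one have $O(\Lambda^{O(1)})$ different boxes. Moreover,
\begin{align}\label{meet}
\big(V(a,b,\sigma,c),V(a',b',\sigma',c')\big) \simeq V(a\wedge a',\,b\wedge b',\,\sigma\vee\sigma',\,c\wedge c').
\end{align}
Similarly, adjoining $[t]_{c'}$ or $[\omega]_{-\sigma'}$ to a box replaces $c$ by $c \wedge c'$ or $\sigma$ by $\sigma\vee\sigma'$.
\end{lemma}
\begin{proof}
By the bi-Lipschitz property and admissibility, $|\nabla^2(\psi_z-\psi_{z'})| \lesssim |z-z'| \lesssim \Lambda R^{b+\sigma}$. Taylor's theorem and the inequality $b-\sigma \leq a$ give the first claim. It lets us move the point of evaluation between $\omega$ and nearby centers, which gives the second. The rest follows because each condition for closeness involves a single parameter, and because the new parameters are again admissible.
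\end{proof}

\begin{lemma}[Lorentz rescaling]\label{rescale}
Let $b \geq 0$, $R^{\sigma} \gtrsim R^\varepsilon$, and $b+\sigma \leq 1-\varepsilon$. Fix $(z_0,\omega_0)$, let $B := B(z_0,\omega_0)$, and introduce the coordinates $\eta := R^\sigma(\omega-\omega_0)$ and
\begin{align*}
X := R^{-b}\nabla(\psi_z-\psi_{z_0})(\omega_0), \quad Y := R^{\sigma-b}(\psi_z-\psi_{z_0})(\omega_0), \quad T := R^{-b-\sigma}(t-t_0).
\end{align*}
Then
\begin{align}\label{model}
R^{\sigma-b}(\psi_z-\psi_{z_0})(\omega) = Y + X\cdot\eta + \tfrac12T\langle B\eta,\eta\rangle + E(X,Y,T,\eta),
\end{align}
where $|\partial^jE| \lesssim_j \Lambda^{4-|j|}R^{-\varepsilon}$ on the ball of radius $\Lambda$, for $1 \leq \Lambda \leq R^{\varepsilon/10}$. The constants are uniform in $b,\sigma,z_0,\omega_0$.
\end{lemma}
\begin{proof}
Let $w = (w_0,w',w_t) := (R^{b-\sigma}Y,R^bX,R^{b+\sigma}T)$ and $\zeta := \omega-\omega_0$. Then
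\begin{align*}
(\psi_z-\psi_{z_0})(\omega) = w_0 + w'\cdot\zeta + Rg(w/R,\zeta),
\end{align*}
where $g$ has uniformly bounded derivatives, vanishes when $w = 0$, vanishes to second order when $\zeta = 0$, and satisfies $\partial_{w_t}\nabla_\zeta^2g(0,0) = B$. Hence, $Rg(w/R,\zeta)-\frac12w_t\langle B\zeta,\zeta\rangle$ is a combination of monomials of the forms $w_0\zeta^2$, $w'\zeta^2$, $w_t\zeta^3$, and $R^{-1}w_t^2\zeta^2$, with coefficients that are smooth functions of $(w/R,\zeta)$. After multiplication by $R^{\sigma-b}$, these become $R^{-2\sigma}Y\eta^2$, $R^{-\sigma}X\eta^2$, $R^{-\sigma}T\eta^3$, and $R^{b+\sigma-1}T^2\eta^2$. Each derivative that falls on a coefficient contributes a further factor $O(R^{-\varepsilon})$.
\end{proof}

When we speak of the \emph{coordinates of a box} $V(b-\sigma,b,\sigma,b+\sigma)$, we mean those of Lemma \ref{rescale}, with $(z_0,\omega_0)$ a fixed pair in the box. They are bounded on the box.

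\section{Reduction to Theorem \ref{density}}
In this section, we show that Theorem \ref{density} implies the estimate in Theorem \ref{main}. We localize to frequencies of size $R$. By interpolation with the standard $L^2$ and $L^\infty$ bounds, which lose $1$ and $R^{N/2}$ respectively \cite{SSS}, it suffices to treat $p = 2+2/\kappa$. After rescaling by $R$ and expanding the symbol in a Fourier series in $z$, we must show that $\|u\|_p^p \lessapprox R^{N/\kappa}\|f\|_p^p$, where
\begin{align*}
u(z) := \int e^{i\rho\psi_z(\omega)}m(\xi)\hat f(\xi)\,d\xi, \qquad |z| \leq c_0R/2,
\end{align*}
and $m$ lies in a bounded subset of $C_c^\infty$ and is supported where $\rho \sim 1$ and $\omega$ is small. The kernel decays rapidly outside a ball of radius $O(R)$, so we may assume that $f$ is supported in that ball. By a dyadic decomposition of $|f|$, it is enough to prove that
\begin{align}\label{goal}
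\|u\|_p^p \lessapprox R^{N/\kappa}\|f\|_2^2 \qquad\text{whenever } \|f\|_\infty \leq 1.
\end{align}
Since $\|u\|_\infty \lesssim \|f\|_2$, we may also assume that $\|f\|_2 \geq R^{-C}$. Suppose that \eqref{goal} fails by a factor $R^\delta$ along some sequence, and fix $\varepsilon \ll \delta$.

Let $J \geq 100/\varepsilon$ be an integer, fixed for now. Choose dyadic numbers $K \sim R^{(1/2-2\varepsilon)/J}$ and $s_0 \sim R^{-\varepsilon}$, and set $s_i := s_0K^{-i}$ for $0 \leq i \leq J$. We split $m$ smoothly into $O(K^2)$ pieces. At the cost of a factor $R^{O(\varepsilon)}$, we may thus assume that $|\rho-\rho_0| \leq K^{-2}$ on its support. Next, we take a smooth partition of unity in $\omega$ at scale $R^{-1/2}$. For a dyadic cube $\theta$, let $m_\theta$ be the sum of the pieces of $m$ centered in $\theta$, and let $u_\theta$ be the corresponding part of $u$.

A \emph{plank} of level $i$ consists of a dyadic cube $\theta$ of side $s_i$, called its cap, and a set $P$ on which
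\begin{align*}
\big(s_i\nabla\psi_z(\omega_\theta),\ K^{-2}\psi_z(\omega_\theta),\ s_i^2t\big)
\end{align*}
ranges over a unit lattice cube; here $\omega_\theta$ is the center of $\theta$. Its \emph{height} is $\sup_P|u_\theta|$, and its \emph{time interval} is its range of $t$. We group the planks with cap $\theta$ into \emph{blocks}, which have dimensions $K^2\times\dots\times K^2\times1\times K^2$ in these coordinates.

The only deep result that we need is the decoupling theorem of Bourgain and Demeter \cite{BD}: If the functions $g_\theta$ have Fourier supports in the $O(K^{-2})$-neighborhoods of boundedly overlapping $O(K^{-1})$-caps on a bounded piece of an elliptic paraboloid in $\R^{d+1}$, with curvatures $\sim1$, then $\|\sum g_\theta\|_{2+4/d} \lesssim_\gamma K^\gamma(\sum\|g_\theta\|_{2+4/d}^2)^{1/2}$ for every $\gamma > 0$.

\begin{lemma}\label{step}
Let $Q$ be a block of level $i < J$ with cap $\theta$, and let $\fY$ be a nonempty set of planks in $Q$ of height at least $h \geq R^{-O(1)}$. Then there exist $\fY(Q) \subseteq \fY$ with $\#\fY(Q) \approx \#\fY$, a set $\fW(Q)$ of planks of level $i+1$, and dyadic numbers $\mu,\nu,h'$ with $K^{-C} \leq h'/h \leq K^C$, such that:
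\begin{itemize}
\item[\textnormal{(a)}] $\fY(Q)$ occupies $\sim\nu$ time intervals, with comparably many planks in each;
\item[\textnormal{(b)}] $\fW(Q)$ is divided equally among $\sim\mu$ caps $\theta' \subset \theta$, and its planks have height at least $h'$ and meet the $R^{o(1)}$-dilate of $Q$;
\item[\textnormal{(c)}] the ratio $\Gamma := \#\fY(Q)h^2/(\#\fW(Q)h'^2K^N)$ satisfies
\begin{align*}
\Gamma \lessapprox \nu \quad\quad\text{and}\quad\quad \Gamma^{n_+/2} \lessapprox \mu K^Nh'^2/h^2.
\end{align*}
\end{itemize}
\end{lemma}
\begin{proof}
Apply Lemma \ref{rescale} with $R^b = R^\sigma = s_i^{-1}$, $z_0 \in Q$, and $\omega_0 = \omega_\theta$, and put $\tilde Y := K^{-2}Y$. In the variables $(X,\tilde Y,T)$, the planks of $Q$ are unit cubes. For each cap $\theta' \subset \theta$ of level $i+1$, with rescaled center $\eta'$, let
\begin{align*}
g_{\theta'} := e^{-i\rho_0Y}\chi(K^{-3}(X,Y,T))\,u_{\theta'},
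\end{align*}
where $\chi \in C_c^\infty$ equals $1$ on the unit ball. By Lemma \ref{rescale}, derivatives of order $j$ of $e^{i\rho E}\chi(K^{-3}\cdot)$ are $O(K^{-3j})$. Therefore, up to a negligible error, $g_{\theta'}$ has Fourier support in the set
\begin{align}\label{support}
|\zeta-\rho_0\eta'| \lesssim K^{-1}, \qquad |\zeta_{\tilde Y}| \lesssim 1, \qquad |\zeta_T-\langle B\zeta,\zeta\rangle/(2\rho_0)| \lesssim K^{-2}.
\end{align}
We cut $g_{\theta'}$ into wave packets by a Schwartz partition of unity with compact Fourier support, adapted to the unit cubes in the coordinates $(K^{-1}(X+TB\eta'),\tilde Y,K^{-2}T)$. This preserves \eqref{support}. Call these cubes tubes. Only tubes meeting the $R^{o(1)}$-dilate of $Q$ matter on $Q$. By \eqref{model}, each of them meets $R^{o(1)}$ planks with cap $\theta'$, and conversely.

Define the height of a tube as the supremum of $|u_{\theta'}|$ over its $R^{o(1)}$-dilate. Tubes of height below $K^{-C}h$ contribute less than $h/2$ in total, and we discard them. We sort the others by their dyadic height $h'$ and then by the dyadic number $M$ of tubes of that height with the same cap. There are $O(\log^2R)$ classes. So for one class, the sum $g$ of its packets satisfies $\sup_P|g| \gtrapprox h$ for $\gtrapprox\#\fY$ of the planks $P \in \fY$. Pigeonholing among these planks gives $\fY(Q)$ with property (a). Let $\sim\mu$ be the number of caps in the class. The dilate of each of its tubes meets a plank of height $\gtrsim h'$. After adjusting $h'$ by a constant, we obtain $\fW(Q)$ as in (b), with $\#\fW(Q) \approx \mu M$.

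The Fourier support of $g$ is bounded. Thus, for planks with a common time interval, Bernstein's inequality and orthogonality in $X$ give
\begin{align*}
\nu^{-1}\#\fY(Q)h^2 \lessapprox \sup_T\|g(\cdot,T)\|_2^2 \lesssim \mu Mh'^2K^N.
\end{align*}
This is the first bound in (c). For the second, let $p_+ := 2+4/n_+$. Diagonalize $B$ and write $\zeta = (\zeta_+,\zeta_0)$, where $\zeta_+$ corresponds to $n_+$ positive eigenvalues of size $\sim1$. Group the caps into $O(K^{N-n_+})$ slabs according to the value of $\zeta_0$ at scale $K^{-1}$. By interpolation between $L^2$ and $L^\infty$, the slabs decouple in $\ell^2L^{p_+}$ at a cost $K^{(N-n_+)(1/2-1/p_+)}$. On a slab, the quadratic form in $\zeta_0$ is affine up to $O(K^{-2})$, so the Bourgain--Demeter theorem applies after a shear and Fubini's theorem. Hence,
\begin{align*}
\#\fY(Q)h^{p_+} \lessapprox \|g\|_{p_+}^{p_+} \lessapprox (\mu K^{N-n_+})^{2/n_+}\mu Mh'^{\,p_+}K^{N+2},
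\end{align*}
which rearranges to the second bound. Finally, if $h' > K^Ch$, we lower $h'$ to about $K^Ch$. Then $\Gamma \leq 1$, and (b) and (c) still hold.
\end{proof}

\begin{lemma}\label{bessel}
If $\fY$ is a set of planks of level $i$ with a common time interval and heights at least $h$, then $\#\fY\, h^2s_i^{-N} \lesssim \|f\|_2^2$.
\end{lemma}
\begin{proof}
Fix a cap $\theta$ and a point $z_P$ in each plank with that cap. Given two of these points, let $(X,Y) := (s_i\nabla(\psi_z-\psi_{z'}),\psi_z-\psi_{z'})(\omega_\theta)$. Then $s_i^2|z-z'| \lesssim 1+s_i|(X,Y)|$, so
\begin{align*}
(\psi_z-\psi_{z'})(\omega_\theta+s_i\eta) = Y+X\cdot\eta+O(1+s_i|(X,Y)|),
\end{align*}
with the same bound on the derivatives of the error. Integrating by parts in $(\rho,\rho\eta)$, we see that the functions $e^{i\rho\psi_{z_P}(\omega)}$, smoothly cut off to $\rho \sim 1$ and $\omega \in 3\theta$, have inner products $O(s_i^N(1+|(X,Y)|)^{-2n})$. Schur's test gives $\sum_P|u_\theta(z_P)|^2 \lesssim s_i^N\|m_\theta\hat f\|_2^2$. Now sum over $\theta$.
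\end{proof}

We now iterate Lemma \ref{step}. By the triangle inequality and pigeonholing, there is a set $\fY_0$ of planks of level $0$, with heights at least $h_0 \geq R^{-O(1)}$, such that
\begin{align}\label{start}
\#\fY_0\,h_0^p \geq R^{N/\kappa+\delta-O(\varepsilon)}\|f\|_2^2.
\end{align}
Given $\fY_i$ and $h_i$, apply the lemma in each block. Keep a family of blocks for which $\mu,\nu,h'$ take fixed values $\mu_i,\nu_i,h_{i+1}$, for which $\#\fY(Q) \sim y_i$ and $\#\fW(Q) \sim y_i'$, and which contains $\gtrapprox\#\fY_i$ of the planks. Let $\fY_{i+1}$ be the union of the corresponding sets $\fW(Q)$. A plank belongs to at most $R^{o(1)}$ of them, so
\begin{align}\label{count}
\#\fY_{i+1} \approx \#\fY_i\,y_i'/y_i.
\end{align}
Set $M_i := h_i^2s_i^{-N}$ and $W_i := \#\fY_iM_i/\|f\|_2^2$. Then (c) becomes
\begin{align}\label{recursion}
W_i \lessapprox \nu_iW_{i+1} \quad\quad\text{and}\quad\quad M_iW_i^{n_+/2} \lessapprox \mu_iM_{i+1}W_{i+1}^{n_+/2}.
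\end{align}

Next, we construct the random pair. Choose a plank $\Pi_J \in \fY_J$ uniformly. Given $\Pi_{i+1}$, take a fixed retained block $Q$ with $\Pi_{i+1} \in \fW(Q)$, and choose $\Pi_i \in \fY(Q)$ uniformly. This is a Markov chain with nested caps $\theta_i$. Fix a point $z_i$ in each $\Pi_i$, let $z := z_0$, and let $\omega$ be the center of $\theta_J$. By (b) and \eqref{model},
\begin{align}\label{drift}
|(\psi_{z_i}-\psi_{z_{i+1}})(\omega)| + s_i|\nabla(\psi_{z_i}-\psi_{z_{i+1}})(\omega)| + s_i^2|t_i-t_{i+1}| \lessapprox K^2.
\end{align}
We record two bounds for $i \leq i'$. First, by \eqref{drift}, an interval of length $s_i^{-2}$ containing $t$ determines the time intervals of $\Pi_i,\dots,\Pi_{i'}$. So by (a), for any such interval $S$,
\begin{align}\label{timeprob}
\bbP(t \in S \,|\, \Pi_{i'},\dots,\Pi_J) \lessapprox \prod_{i \leq j < i'}\nu_j^{-1}.
\end{align}
Second, by \eqref{count}, every possible value of $(\Pi_i,\dots,\Pi_J)$ has probability $\approx (\#\fY_i\prod_{j \geq i}y_j')^{-1}$. Given $\Pi_j$, there are $O(y_j')$ possibilities for $\Pi_{j+1}$, and $O(y_j'/\mu_j)$ if its cap is prescribed. Hence,
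\begin{align}\label{capprob}
\bbP(\Pi_i = \Pi,\ \theta_{i'} = \theta) \lessapprox (\#\fY_i)^{-1}\prod_{i \leq j < i'}\mu_j^{-1}.
\end{align}

We now let $J \rightarrow \infty$ with $R$, so slowly that all of the preceding losses remain $R^{o(1)}$ in total. Then $K = R^{o(1)}$. Summing \eqref{drift} and using Lemma \ref{close}, we get $\Pi_i \simeq P_b$ whenever $s_i \approx R^{-b}$. The quantities $M_i$, $W_i$, and $\prod_{j<i}\nu_j$ change by factors $K^{O(1)}$ at each step. So along a subsequence, their logarithms in base $R$ converge to Lipschitz functions of $b \in [\varepsilon,1/2-\varepsilon]$, which we denote by $M(b)$, $w(b)$, and $A(2b)$. Note that $A(2\varepsilon) = 0$. Set
\begin{align*}
q := M + \frac{n_+}{2}w,
\end{align*}
and let $\lambda$ maximize $A(c)-\varepsilon c$ over $[2\varepsilon,1-2\varepsilon]$, so that (iii) holds.

Apply Lemma \ref{regular} to the boxes. The tuple in \eqref{timeprob} determines $(P_b,[t]_{c'})$ if $s_{i'}^{-2} \approx R^{c'}$ and $c' \leq 2b$, so (i) holds. For (ii), note that before conditioning, the values of $\Pi_i$ with probability less than $R^{-\gamma}/\#\fY_i$ have total probability at most $R^{-\gamma}$. They are therefore still exceptional afterward. For the other values, \eqref{capprob} and the Markov property give
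\begin{align*}
\bbP(\theta_{i'} \,|\, \Pi_i,[t]_c) = \bbP(\theta_{i'} \,|\, \Pi_i) \lessapprox R^\gamma\prod_{i \leq j < i'}\mu_j^{-1}.
\end{align*}
Letting $\gamma \rightarrow 0$ and using \eqref{recursion}, we get (ii).

Let $V = V(a,b,\sigma,\lambda)$ be given by Theorem \ref{density}. We claim that
\begin{align}\label{mass}
H(P_{\lambda/2}|V) + M(\lambda/2) \leq a + N(1-\sigma).
\end{align}
Fix a value of $V$ and a pair $(z^*,\omega^*)$ in it. The planks $\Pi_i$ compatible with this value, where $s_i \approx R^{-\lambda/2}$, occupy $R^{o(1)}$ time intervals. Let $z$ be any point of one of them. By integration by parts, the piece of $u_{\theta_i}(z)$ with $R^{-1/2}$-cap centered at $\omega$ depends, up to a negligible error, only on the values $f(v',v_n)$ with
\begin{align*}
|v'-\nabla\psi_z(\omega)| \lessapprox R^{1/2}, \qquad |v'\cdot\omega+v_n-\psi_z(\omega)| \lessapprox 1.
\end{align*}
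Here $|\omega-\omega^*| \lessapprox R^{-\sigma}$. By Lemma \ref{close} and the inequality $2b \leq 1+a$, these points lie in
\begin{align*}
\Omega(\omega) := \{v : |v'-\nabla\psi_{z^*}(\omega)| \lessapprox R^{(1+a)/2},\ |v'\cdot\omega+v_n-\psi_{z^*}(\omega)| \lessapprox R^a\}.
\end{align*}
Since $|\nabla^2\psi_{z^*}| \lesssim R$, moving $\omega$ by $R^{(a-1)/2}$ only changes the constants in this definition. Also, $R^{(a-1)/2} \leq R^{-\sigma}$. Thus, the union $\Omega$ of the relevant sets has measure
\begin{align*}
|\Omega| \lessapprox R^{N(\frac{1-a}{2}-\sigma)}R^{a+N\frac{1+a}{2}} = R^{a+N(1-\sigma)}.
\end{align*}
Lemma \ref{bessel}, applied to $f\chi_\Omega$, now gives \eqref{mass}, since $\|f\|_\infty \leq 1$.

Finally, there are $R^{2\varepsilon+o(1)}$ time intervals of level $J$, so Lemma \ref{bessel} gives $w(1/2-\varepsilon) \leq 2\varepsilon$. The choice of $\lambda$ gives $A(1-2\varepsilon) \leq A(\lambda)+\varepsilon$. By \eqref{recursion}, it follows that
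\begin{align*}
w(\lambda/2) \leq 3\varepsilon \quad\quad\text{and}\quad\quad w(\varepsilon) \leq A(\lambda)+3\varepsilon.
\end{align*}
Inserting these bounds and \eqref{mass} into Theorem \ref{density}, we get $M(\varepsilon)+\kappa w(\varepsilon) \leq N+O(\varepsilon)$. On the other hand, \eqref{start} implies that $w(\varepsilon)+M(\varepsilon)/\kappa \geq N/\kappa+\delta-O(\varepsilon)$. This is a contradiction for small $\varepsilon$, and \eqref{goal} follows.

\section{Proof of Theorem \ref{density}}
We will pass from short boxes to long ones while keeping track of their density. A box can be lengthened either by narrowing its aperture or by increasing its width. The first operation is favorable when the directions in the box are narrow. When they are broad, the incidence estimates below show that some combination of the two is favorable.

\subsection{Preliminaries}
For a bounded random vector $\bp$, we write $\bp_h := [\bp]_{-h}$. Whenever we introduce new variables, we apply Lemma \ref{regular} again; this does not alter any entropy already defined. The first lemma is a high-low estimate, for points and lines or for points and null hyperplanes.

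\begin{lemma}\label{incidence}
Let $Q$ be a variable and $\bp,\bl$ bounded random vectors, in one of the following settings:
\begin{itemize}
\item[\textnormal{(a)}] $\bp = (X,T) \in \R^{k+1}$, $\bl = (X_0,\Xi) \in \R^{2k}$, $\Phi := X-X_0-T\Xi$, and $(e,d) := (k,3k)$;
\item[\textnormal{(b)}] $\bp = (X,Y,T) \in \R^{N+2}$, $\bl = (\eta,v) \in \R^{N+1}$, $\Phi := Y+X\cdot\eta+\frac12T\langle B\eta,\eta\rangle-v$, and $(e,d) := (1,N+3)$, where $B$ is a bounded matrix depending only on $Q$.
\end{itemize}
If $|\Phi(\bp,\bl)| \lesssim R^{-L}$, then there exists $h \in [0,L]$ such that
\begin{align*}
2I(\bp_L;\bl_L|Q) \geq 2eL + H(\bp_h|Q) + H(\bl_h|Q) - dh.
\end{align*}
\end{lemma}
\begin{proof}
By regularity, we can fix a value of $Q$ such that, with conditional probability at least $1/2$, the conditional informations of $(\bp_L,\bl_L)$ and of all $\bp_h$ and $\bl_h$, $h \leq L$, are within $o(1)$ of their limits. (It suffices to arrange this on a grid of values $h$ that becomes dense slowly.) Let $\mu$ and $\nu$ be the conditional laws of $\bp$ and $\bl$, each restricted to the points all of whose cubes are typical in this sense. At least $R^{H(\bp_L,\bl_L|Q)-o(1)}$ typical pairs of cubes occur, and so
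\begin{align}\label{lower}
(\mu\times\nu)\{|\Phi| \lesssim R^{-L}\} \gtrapprox R^{-I(\bp_L;\bl_L|Q)}.
\end{align}
We majorize the indicator by $\chi(R^L\Phi)$, where $\chi \geq 0$ and $\hat\chi \in C_c^\infty(\R^e)$. A Littlewood--Paley decomposition gives
\begin{align*}
\chi(R^L\Phi) = R^{-eL}\sum_\varrho \mathcal K_\varrho, \qquad \mathcal K_\varrho := \varrho^{-e}\chi_\varrho(\Phi/\varrho).
\end{align*}
Here $\varrho \in [R^{-L},1]$ is dyadic, the functions $\hat\chi_\varrho$ are bounded in $C_c^\infty$, and they are supported where $|\zeta| \sim 1$ unless $\varrho = 1$.

On bounded sets, the operator with kernel $\mathcal K_\varrho$ has $L^2$ norm $O(\varrho^\gamma)$, where $\gamma = 1/2$ in (a) and $\gamma = N/2$ in (b). In (a), this follows from Plancherel's theorem in $X_0$ and the bound
\begin{align*}
\int_{|\Xi| \lesssim 1}|\hat g(\zeta,-\zeta\cdot\Xi)|^2d\Xi \lesssim |\zeta|^{-1}\int|\hat g(\zeta,\tau)|^2d\tau.
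\end{align*}
In (b), we fix $T$, use Plancherel's theorem in $v$ and the identity
\begin{align*}
\int|\hat g_T(\zeta\eta,\zeta)|^2d\eta = |\zeta|^{-N}\int|\hat g_T(\eta,\zeta)|^2d\eta,
\end{align*}
and then integrate in $T$. The same bound holds for the kernels $(\varrho\partial_{\bp})^j(\varrho\partial_{\bl})^{j'}\mathcal K_\varrho$, which are sums of kernels of the same kind multiplied by monomials.

Let $d_1,d_2$ be the dimensions of $\bp,\bl$. By the Sobolev embedding on each $\varrho$-cube $S$ and duality, $\mu = \sum_{|j| \leq d_1}(\varrho\partial)^jg_j$, where the $g_j$ are supported in a bounded set and $\|g_j\|_2^2 \lesssim \varrho^{-d_1}\sum_S\mu(S)^2$. The same is true of $\nu$. Since $d_1+d_2-2\gamma = d$, we obtain, for $\varrho = R^{-h}$,
\begin{align*}
\Big|\iint \mathcal K_\varrho\,d\mu\,d\nu\Big| \lessapprox R^{(dh-H(\bp_h|Q)-H(\bl_h|Q))/2}.
\end{align*}
Summing over $\varrho$ and comparing with \eqref{lower} proves the lemma.
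\end{proof}

The second lemma is the consequence of broadness that we will use.

\begin{lemma}\label{spread}
Let $Q$ be a variable and $(X,T,\Xi) \in \R^N\times\R\times\R^N$ a bounded random vector. Set $\bp := (X,T)$ and $\bl := (X-T\Xi,\Xi)$. Let $L \leq 1$, $\delta \geq 0$, $0 \leq \beta \leq k$, and $\alpha+\beta > k$, and suppose that
\begin{align*}
H(\Xi_h|\bp_L,Q) \geq \beta h \quad\text{and}\quad H(T_h|\bl_L,Q) \geq \alpha h-\delta \quad\text{for } 0 \leq h \leq L.
\end{align*}
Then $I(\bp_L;\bl_L|Q) \geq kL-C\delta$, where $C$ depends only on $k$ and $\alpha+\beta-k$.
\end{lemma}
\begin{proof}
After discarding an event of probability $o(1)$, we may assume that, given $(\bp_L,Q)$, the law of $\Xi$ assigns mass $\lessapprox \varrho^\beta$ to each ball of radius $\varrho \geq R^{-L}$. Let $G$ be an independent $k\times N$ matrix with independent entries, uniform in $R^{-1}\Z\cap[-1,1]$. For bounded $v$, we have
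\begin{align*}
\bbP(|Gv| \lesssim R^{-h}) \lesssim \min\{1,(R^h|v|)^{-k}\}.
\end{align*}
Since $\beta \leq k$, two copies of $\Xi$ that are independent given $(\bp_L,Q)$ have the same $(G\Xi)_h$ with probability $\lessapprox R^{-\beta h}$. By Markov's inequality, the conditional probability of $(G\Xi)_h$ given $(\bp_L,Q,G)$ is at most $R^{\gamma-\beta h}$, outside an event of probability $\lessapprox R^{-\gamma}$. So after regularization, $H((G\Xi)_h|\bp_L,Q,G) \geq \beta h$.

We adjoin $G$ to $Q$, which affects neither the hypotheses nor the conclusion. Let $\bp' := (GX,T)$ and $\bl' := (G(X-T\Xi),G\Xi)$. Then
\begin{align*}
H(\bl'_h|\bp'_h,Q) + H(\bp'_h|\bl'_h,Q) \geq (\alpha+\beta)h-\delta.
\end{align*}
Let $Z(h) := I(\bp'_h;\bl'_h|Q)-kh$, and let $L_0$ minimize $Z$ on $[0,L]$. Part (a) of Lemma \ref{incidence}, at scale $L_0$, gives $h \leq L_0$ such that
\begin{align*}
2Z(L_0) \geq H(\bp'_h|Q)+H(\bl'_h|Q)-3kh \geq 2Z(h)+(\alpha+\beta-k)h-\delta.
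\end{align*}
By minimality, $h \leq \delta/(\alpha+\beta-k)$. Since $Z(h) \geq -kh$, we get $Z(L) \geq Z(L_0) \geq -C\delta$. Finally, $I(\bp_L;\bl_L|Q) \geq I(\bp'_L;\bl'_L|Q)$.
\end{proof}

We now assume the hypotheses of Theorem \ref{density}. Write $b^* := \min\{b,\lambda/2\}$. For a box $V = V(a,b,\sigma,c)$ with $\varepsilon \leq \sigma \leq b^*$ and $2\varepsilon \leq c \leq 2b^*$, define the \emph{density}
\begin{align*}
D(V) := H(P_{b^*}|V)+q(b^*)-a+N\sigma.
\end{align*}
By \eqref{meet}, $(P_{b^*},V) \simeq (P_{b^*},[t]_c)$. Therefore,
\begin{align}\label{Dformula}
D(V) = \pi(b,c)-H(V)-a+N\sigma, \qquad \pi(b,c) := H(P_{b^*},[t]_c)+q(b^*).
\end{align}

\begin{lemma}\label{monotone}
The density is nondecreasing in $b$ and in $c$. It is nonincreasing in $a$, while $D+a$ is nondecreasing in $a$.
\end{lemma}
\begin{proof}
Enlarging $V$ can only increase an entropy conditioned on $V$. Decreasing $a$ by $h$ splits a box into $O(R^h)$ boxes. This proves everything except monotonicity in $b$ for $b \leq \lambda/2$. Let $b < b' \leq \lambda/2$, and let $V'$ be the box with $b'$ in place of $b$. By \eqref{meet}, $(P_{b'},V)$ determines $P_b$. Hence, by (ii),
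\begin{align*}
H(P_{b'}|V') \geq H(P_{b'}|V) = H(P_b|V)+H(P_{b'}|P_b,[t]_c) \geq H(P_b|V)+q(b)-q(b'). &\qedhere
\end{align*}
\end{proof}

\subsection{Main proof}
By (i), $A$ is $1$-Lipschitz. Let $\mathcal O$ be an open set of measure at most $\varepsilon$ containing the endpoints of $[2\varepsilon,\lambda]$ and all points at which $A$ is not differentiable. Set
\begin{align*}
g(c) := (1+2\varepsilon)c-A(c)+(k+1)|\mathcal O\cap[0,c]|,
\end{align*}
and note that $g$ is strictly increasing. On the triangle $\Delta := \{(b,\sigma) : \varepsilon \leq \sigma \leq b,\ b+\sigma \leq \lambda\}$, we define the continuous functions
\begin{align*}
\fD(b,\sigma) &:= D\big(V(\max\{b-\sigma,\varepsilon\},b,\sigma,b+\sigma)\big),\\
\Theta(b,\sigma) &:= \fD(b,\sigma)-k\sigma-k(b-b^*)+g(b+\sigma).
\end{align*}
Increasing the thickness, width, and length in that order, Lemma \ref{monotone} gives
\begin{align}\label{grow}
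\fD(b+h,\sigma) \geq \fD(b,\sigma)-h \qquad\text{for } 0 \leq h \leq \varepsilon.
\end{align}

Let $(b,\sigma)$ maximize $\Theta$, and let $c := b+\sigma$. We will show that $c \geq \lambda-\varepsilon$. This suffices. Indeed, \eqref{grow} then gives
\begin{align*}
\Theta(\lambda-\sigma,\sigma) \geq \Theta(\varepsilon,\varepsilon)-O(\varepsilon) \geq q(\varepsilon)-A(2\varepsilon)-O(\varepsilon),
\end{align*}
and so
\begin{align*}
\fD(\lambda-\sigma,\sigma) \geq q(\varepsilon)+\Big(\frac k2-1\Big)\lambda+A(\lambda)-A(2\varepsilon)-O(\varepsilon).
\end{align*}
Since $k \geq 2$ and $\lambda \geq A(\lambda)-A(2\varepsilon)$, the theorem follows. (This is the only use of the hypothesis $r \geq 3$.)

Suppose, then, that $c < \lambda-\varepsilon$. If $c \in \mathcal O$, then \eqref{grow} shows that a small increase of $b$ increases $\Theta$. If $b-\sigma < \varepsilon$, then $b < \lambda/2$, and a small increase of $b$ leaves the thickness unchanged; by Lemma \ref{monotone}, it again increases $\Theta$. So we may assume that
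\begin{align*}
a := b-\sigma \geq \varepsilon \quad\quad\text{and that}\quad\quad \alpha := A'(c) \in [0,1] \text{ exists}.
\end{align*}
In particular, $c < 2b^*$, $\sigma < b^*$, and
\begin{align}\label{gincrement}
g(c+h)-g(c) \geq (1-\alpha+2\varepsilon)h-o(h) \qquad\text{as } h \rightarrow 0^+.
\end{align}
We will use the abbreviations
\begin{align*}
\bx{a',b',\sigma',c'} := V(a+a',b+b',\sigma+\sigma',c+c'), \qquad V := \bx{0,0,0,0},
\end{align*}
and $\tau(h) := \pi(b,c)-\pi(b,c+h)$. By (i), for $0 \leq h \leq h' \leq 2b^*-c$,
\begin{align}\label{tau}
\tau(h')-\tau(h) = H([t]_{c+h} \,|\, P_{b^*},[t]_{c+h'}) \geq A(c+h')-A(c+h).
\end{align}
We derive a contradiction separately for $\alpha = 0$ and for $\alpha > 0$.

\subsection{Sparse case}
Suppose that $\alpha = 0$. If $b < \lambda/2$, then \eqref{grow} and \eqref{gincrement} already contradict maximality, so let $b \geq \lambda/2$. The function $A(c+h)-A(c)-\varepsilon h$ is negative for small $h > 0$. By (iii), it has a first positive zero $\ell \leq \lambda-c$. Thus,
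\begin{align}\label{twoends}
g(c+\ell)-g(c) \geq (1+\varepsilon)\ell \quad\text{and}\quad A(c+\ell)-A(c+\ell-\gamma) \geq \varepsilon\gamma \quad (0 \leq \gamma \leq \ell).
\end{align}
Both $(b+\ell,\sigma)$ and $(b,\sigma+\ell)$ lie in $\Delta$. Consider the boxes
\begin{align*}
V^+ := \bx{\ell,\ell,0,\ell}, \qquad V^- := \bx{0,0,\ell,\ell}.
\end{align*}
Let $(z',\omega')$ be a copy of $(z,\omega)$ that is conditionally independent given $V^-$, and let $V'$ be its version of $V$. Fix $0 < \gamma < \min\{\varepsilon,\ell\}$. Since $(P_{b^*},[t]_{c+\ell})$ determines $V^-$, \eqref{tau} and \eqref{twoends} give $H([t]_{c+\ell-\gamma}|V^-) > 0$. By regularity, $|t-t'| \geq R^{c+\ell-\gamma}$ with probability $1-o(1)$.

On this event, $V$ and $V'$ nearly determine the direction. Indeed, fix pairs $(z_1,\omega_1)$ in $V$ and $(z_0,\omega_0)$ in $V'$. By Lemma \ref{close}, $|\nabla(\psi_{z_1}-\psi_{z_0})(\omega)| \lesssim R^b$. In the coordinates of Lemma \ref{rescale} with parameters $(b+\ell,\sigma)$, this reads
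\begin{align*}
X+TB\eta+\nabla_\eta E = O(R^{-\ell}),
\end{align*}
where $(X,Y,T)$ is fixed and bounded, $|T| \gtrsim R^{-\gamma}$, and $\nabla_\eta^2E = O(R^{-\varepsilon})$. The matrix $B$ has $r$ eigenvalues of size $\sim1$. Once the other $N-r$ components of $\eta$ are known to within $R^{-\ell}$, these $r$ components are known to within $O(R^{\gamma-\ell})$. So there are $O(R^{(N-r)\ell+r\gamma})$ possibilities for $[\omega]_{-\sigma-\ell}$, and hence for $V^-$.

Each of $V$ and $V'$ determines $V^+$. Taking limits of Shannon entropies and letting $\gamma \rightarrow 0$, we conclude that
\begin{align*}
H(V^-)+2H(V|V^-) = H(V^-,V,V') \leq 2H(V)-H(V^+)+(N-r)\ell.
\end{align*}
Moreover, $H(V|V^-) \geq H([t]_c|V^-) \geq \tau(\ell)$. By \eqref{Dformula},
\begin{align*}
D(V^+)+D(V^-)-2D(V) \geq (r-1)\ell.
\end{align*}
Now $\fD(b+\ell,\sigma) = D(V^+)$, and $\fD(b,\sigma+\ell) \geq D(V^-)$ by Lemma \ref{monotone}. Therefore,
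\begin{align*}
\Theta(b+\ell,\sigma)+\Theta(b,\sigma+\ell)-2\Theta(b,\sigma) \geq (r-1-2k+2+2\varepsilon)\ell > 0,
\end{align*}
since $2k \leq r+1$. This contradicts maximality.

\subsection{Broad case}
Suppose that $\alpha > 0$. We first check that the directions in $V$ are broad. Let $F(h) := H([\omega]_{-\sigma-h}|V)$. For small $h$, Lemma \ref{monotone} and \eqref{Dformula} give
\begin{align*}
\fD(b,\sigma+h) \geq D(\bx{0,0,h,0}) = \fD(b,\sigma)+Nh-F(h).
\end{align*}
Set $\beta_0 := N-k+1-\alpha+\varepsilon$. By maximality and \eqref{gincrement}, we have $F(h)-\beta_0h \geq \varepsilon h/2$ on some interval $[0,h_0]$. Given a small $h_1 > 0$, let $\ell$ minimize $F(h)-\beta_0h$ over $[h_1,h_0]$. Then $\varepsilon\ell/2 \leq F(h_1) \leq Nh_1$. Thus, there are arbitrarily small $\ell > 0$ such that
\begin{align}\label{broad}
F(\ell+h)-F(\ell) \geq \beta_0h \qquad\text{for } 0 \leq h \leq \ell.
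\end{align}
We work with such an $\ell$, small enough that $c+2\ell \leq 2b^*$ and $\sigma+2\ell \leq b^*$. Below, $o(\ell)$ refers to the limit $\ell \rightarrow 0$. Let
\begin{align*}
U := \bx{0,0,\ell,0}, \qquad U^+ := \bx{0,\ell,\ell,2\ell}.
\end{align*}
The next lemma says that the pairs in $U^+$ spread out in at least $k$ spatial dimensions.

\begin{lemma}\label{growth}
If $0 \leq s \leq \ell$ and $0 \leq c' \leq s+\ell$, then
\begin{align*}
H(\bx{0,s,\ell,c'} \,|\, U^+) \geq k(\ell-s)+\tau(2\ell)-\tau(c')-o(\ell).
\end{align*}
\end{lemma}
\begin{proof}
We apply Lemma \ref{spread} in the coordinates of $Q := U^+$, with $\Xi := -B\eta$ and $L := \ell-s$. We have $(Q,\bp_L) \simeq U_s := \bx{0,s,\ell,s+\ell}$, which is determined by $U$. Given $Q$, each value of $\Xi_h$ is compatible with $O(R^{(N-r)h})$ values of $\eta_h$. So by \eqref{broad} and the inequality $r-k \geq k-1$,
\begin{align*}
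H(\Xi_h|\bp_L,Q) \geq H([\omega]_{-\sigma-\ell-h}|U)-(N-r)h \geq (k-\alpha+\varepsilon)h.
\end{align*}
By \eqref{model}, $X-T\Xi$ equals $R^{-b-\ell}\nabla(\psi_z-\psi_{z_0})(\omega)$ up to $O(R^{-\varepsilon})$. It follows that $(P_{b^*},[t]_{c+2\ell})$ determines $(Q,\bl_L)$. So by \eqref{tau},
\begin{align*}
H(T_h|\bl_L,Q) \geq \tau(2\ell)-\tau(2\ell-h) \geq \alpha h-o(\ell).
\end{align*}
Take $\beta := \min\{k,k-\alpha+\varepsilon\}$. Then $\alpha+\beta-k = \min\{\alpha,\varepsilon\}$ is positive and independent of $\ell$, and Lemma \ref{spread} gives
\begin{align*}
H(U_s|U^+) = I(\bp_L;\bl_L|Q)+H(\bp_L|\bl_L,Q) \geq k(\ell-s)+\tau(2\ell)-\tau(s+\ell)-o(\ell).
\end{align*}
Finally, $(P_{b^*},[t]_{c+s+\ell})$ determines $U_s$, so $H([t]_{c+c'}|U_s) \geq \tau(s+\ell)-\tau(c')$. Adding the last two bounds proves the lemma.
\end{proof}

Lemma \ref{growth} concerns boxes of fixed thickness. To widen a box without narrowing its aperture, we must also thicken it, and this could dilute the density. The next lemma controls that loss.

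\begin{lemma}\label{highlow}
There exists $s \in [0,\ell]$ such that $V_1 := \bx{s,s,0,s}$ and $V_2 := \bx{s,\ell,\ell-s,2\ell-s}$ satisfy
\begin{align*}
2H(V)-H(V_1)-H(V_2)-2s+N(\ell-s) \geq 2H(U|U^+)-2\ell.
\end{align*}
\end{lemma}
\begin{proof}
We apply part (b) of Lemma \ref{incidence} in the coordinates of $Q := \bx{\ell,\ell,0,\ell}$, with $L := \ell$ and with $v$ equal to the left-hand side of \eqref{model}. Write the resulting $h$ as $\ell-s$. By Lemma \ref{close},
\begin{align*}
(Q,\bp_h) \simeq V_1, \qquad (Q,\bl_h) \simeq S' := \bx{s,\ell,\ell-s,\ell}.
\end{align*}
Likewise, $(Q,\bp_\ell) \simeq V$, $(Q,\bl_\ell) \simeq S := \bx{0,\ell,\ell,\ell}$, and $(V,S) \simeq U$. The conclusion of Lemma \ref{incidence} is thus
\begin{align}\label{hl}
2H(V)-H(V_1)-H(S')-2s+N(\ell-s) \geq 2H(U|S)-(\ell-s).
\end{align}
It remains to lengthen $S$ and $S'$. Let $S'' := \bx{0,\ell,\ell,2\ell-s}$, and set
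\begin{align*}
e_1 := H([t]_{c+\ell}|S'') \leq \ell-s, \qquad e_2 := H(S''|U^+) \leq s.
\end{align*}
Then $H(U|S) = H(U|U^+)-e_1-e_2$. Since $S''$ determines $V_2$, we also have $H(S')-H(V_2) = H([t]_{c+\ell}|V_2) \geq e_1$. Substituting into \eqref{hl} gives the lower bound $2H(U|U^+)-e_1-2e_2-(\ell-s)$, which suffices.
\end{proof}

The boxes $V_1$ and $V_2$ correspond to the points $(b+s,\sigma)$ and $(b+\ell,\sigma+\ell-s)$ of $\Delta$. Let $\Sigma := D(V_1)+D(V_2)-2D(V)$. By Lemma \ref{highlow} and \eqref{Dformula},
\begin{align}\label{Sigma}
\Sigma \geq 2H(U|U^+)-2\ell-\delta_1-\delta_2,
\end{align}
where
\begin{align*}
\delta_1 := \pi(b,c)-\pi(b+s,c+s), \qquad \delta_2 := \pi(b,c)-\pi(b+\ell,c+2\ell-s).
\end{align*}
By \eqref{tau} and \eqref{gincrement}, we also have
\begin{align}
2\tau(2\ell)-\tau(s)-\tau(2\ell-s) &\geq 2\alpha\ell-o(\ell), \label{tausum}\\
g(c+s)+g(c+2\ell-s)-2g(c) &\geq 2(1-\alpha+2\varepsilon)\ell-o(\ell). \label{gsum}
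\end{align}
We claim that
\begin{align}\label{final}
\Theta(b+s,\sigma)+\Theta(b+\ell,\sigma+\ell-s)-2\Theta(b,\sigma) \geq 4\varepsilon\ell-o(\ell).
\end{align}

\subsubsection{Wide subcase}
Suppose that $b \geq \lambda/2$. Then $\delta_1 = \tau(s)$ and $\delta_2 = \tau(2\ell-s)$. Lemma \ref{growth} gives $H(U|U^+) \geq k\ell+\tau(2\ell)-o(\ell)$. So by \eqref{Sigma} and \eqref{tausum},
\begin{align*}
\Sigma \geq 2k\ell-2(1-\alpha)\ell-o(\ell).
\end{align*}
The terms $-k\sigma-k(b-b^*)$ in $\Theta$ contribute $-2k\ell$ to the left-hand side of \eqref{final}. Adding \eqref{gsum}, we get the claim.

\subsubsection{Slender subcase}
Suppose that $b < \lambda/2$; we may assume that $b+\ell \leq \lambda/2$. Let $U_1 := \bx{0,s,\ell,s}$ and $U_2 := \bx{0,\ell,\ell,2\ell-s}$. By Lemma \ref{monotone}, $D(U_j) \geq D(U)$, which means that $\delta_j \leq H(U)-H(U_j)$. So by \eqref{Sigma}, Lemma \ref{growth}, and \eqref{tausum},
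\begin{align*}
\Sigma \geq H(U_1|U^+)+H(U_2|U^+)-2\ell \geq k(\ell-s)-2(1-\alpha)\ell-o(\ell).
\end{align*}
This time the terms $-k\sigma-k(b-b^*)$ contribute $-k(\ell-s)$. Adding \eqref{gsum} again gives the claim.

For small $\ell$, \eqref{final} contradicts maximality. This completes the proof of Theorem \ref{density}.

\section{Sharpness}
It remains to prove the last assertion of Theorem \ref{main}. We use conic versions of the examples of Bourgain \cite{Bourgain2} and Guth, Hickman, and Iliopoulou \cite{GHI}, combined as in \cite{HI}; see also \cite{BHS2}. Let
\begin{align*}
\phi(x,t;\xi) := x\cdot\xi+\frac{\langle M(t)\xi',\xi'\rangle}{2\xi_n}, \qquad \xi = (\xi',\xi_n),
\end{align*}
where $M(t)$ is block diagonal. We take $n_-$ hyperbolic blocks and $l := \lfloor r/2\rfloor-n_-$ elliptic blocks, given respectively by
\begin{align*}
I+\begin{pmatrix}1&t\\t&t^2\end{pmatrix} \quad\quad\text{and}\quad\quad I+\begin{pmatrix}t&t^2\\t^2&t+t^3\end{pmatrix}.
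\end{align*}
We add $N-r$ flat blocks $(1)$ and, if $r$ is odd, one block $(1+t)$. For small $t$, the matrix $M'(t)$ has $n_+$ positive and $n_-$ negative eigenvalues. So $\fF$ has type $(n_+,n_-)$ if its symbol is supported where $t$ is small and $|\xi'| \lesssim \xi_n$. We take the symbol to be $1$ for $t$ near $0$, for $x$ in a large ball, and for the frequencies used below.

Write $\xi' = R\eta$, and let $\chi$ denote a bump function with small support. Let $\hat f$ be the product of $\chi(\xi_n-R)$ and one factor for each block. For an elliptic block, the factor is
\begin{align*}
\sum_{\nu \in R^{-1/2}\Z^2,\ |\nu| \leq 1}\chi(R^{1/2}(\eta-\nu))e^{iR\langle L\nu,\eta\rangle}, \qquad L := \begin{pmatrix}-1&1\\0&-1\end{pmatrix},
\end{align*}
and for any other block, it is $\chi(\eta)e^{-iR|\eta|^2/2}$. Then $\|f\|_\infty \lesssim \|f\|_2$. For the second kind of factor, this is stationary phase. For the first, the terms are concentrated on $R^{-1/2}$-discs about the points $-L\nu$, which have bounded overlap. Hence, $\|f\|_{L^p_s} \lesssim R^s\|f\|_2$.

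Fix $t$ and let $u$ have Fourier transform $e^{i\langle M(t)\xi',\xi'\rangle/(2\xi_n)}\hat f$, so that $\|u\|_2 = \|f\|_2$. Differentiating $\hat u$ and using Plancherel's theorem, we find that $\||x|u\|_2 \lesssim \|f\|_2$ and that, in the coordinates of each block,
\begin{align*}
\|x_1u\|_2 &\lesssim R^{-1}\|f\|_2 &&\text{(flat)},\\
\|(x_2-tx_1)u\|_2 &\lesssim R^{-1}\|f\|_2 &&\text{(hyperbolic)},\\
\|(x_2-tx_1)u\|_2 &\lesssim R^{-1/2}\|f\|_2 &&\text{(elliptic)}.
\end{align*}
The last two bounds hold because the second row of $M(t)-I$, respectively $M(t)+L$, is $t$ times the first. By Chebyshev's inequality, half of the $L^2$ mass of $u$ lies in a bounded set of measure
\begin{align*}
O(R^{-(N-r)-n_--l/2}) = O(R^{\kappa-N}).
\end{align*}
H\"older's inequality gives $\|\fF f\|_p \gtrsim R^{(N-\kappa)(1/2-1/p)}\|f\|_2$. So boundedness requires $s \geq (N-\kappa)(\frac12-\frac1p)$.

Finally, take $\hat f := \chi(\xi_n-R)\chi(\eta)e^{-iR\langle M(0)\eta,\eta\rangle/2}$. Since $M(0)$ is invertible, we again have $\|f\|_{L^p_s} \lesssim R^s\|f\|_2$. For $|t| \leq R^{-1}$, half of the mass of $u$ lies where $|x'| \lesssim R^{-1}$ and $|x_n| \lesssim 1$. So boundedness also requires $s \geq N(\frac12-\frac1p)-\frac1p$, and the proof of Theorem \ref{main} is complete.

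\end{document}
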